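\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Overdetermined problems in convex regions]{Overdetermined elliptic problems in unbounded convex regions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the conjecture of Berestycki, Caffarelli and Nirenberg on overdetermined elliptic problems for convex domains, in every dimension and for every locally Lipschitz nonlinearity. More generally, we consider domains of arbitrary topology whose convex hull is a proper subset of the space and contains no affine $3$--space. If such a domain carries a bounded solution, then either it is a half--space or it is rotationally symmetric about a point, a line or a plane. In $\R^3$ this gives a half--space theorem and the list of all possible convex hulls. The proof adapts the parabolicity argument by which Pigola and Rimoldi obtained a half--space theorem for self--shrinkers.
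\end{abstract}

\subjclass[2020]{35N25, 35B06, 35J61}
\keywords{Overdetermined problems, unbounded domains, half--space theorem, parabolicity}

\maketitle
\tableofcontents

\section*{Introduction}

Let $f\colon[0,+\infty)\to\R$ be locally Lipschitz. A connected open set $\Omega\subsetneq\R^m$ of class $C^2$, $m\ge2$, is called \emph{$f$--extremal} if, for some constant $c\geq0$, there is a bounded solution $u\in C^2(\overline\Omega)$ of
\begin{equation}\label{problem}
\left\{
\begin{array}{ll}
\Delta u+f(u)=0,\quad u>0 & \text{in }\Omega,\\
u=0,\quad \partial_\nu u=c & \text{on }\partial\Omega.
\end{array}
\right.
\end{equation}
Here $\nu$ is the inner unit normal. Regularity is understood locally, so no bound on the geometry of $\partial\Omega$ is imposed at infinity.

For suitable $f$, examples are given by the half--spaces and by the solid cylinders
\begin{equation}\label{cylinders}
\R^k\times\B^{m-k}_R,\qquad k=0,\dots,m-1,
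\end{equation}
a family that goes from balls to slabs. By a theorem of J. Serrin, \cite{Se}, balls are the only bounded examples. H. Berestycki, L. Caffarelli and L. Nirenberg, \cite{BCN1}, conjectured that an $f$--extremal domain with connected complement is a half--space, a cylinder \eqref{cylinders}, or the complement of such a cylinder.

In this generality the conjecture is false. P. Sicbaldi, \cite{Si}, found periodic perturbations of cylinders, and further counterexamples were constructed in \cite{DPW,FMW,RRS2}. The problem has thus become to decide under which geometric conditions rigidity survives. The positive results known to us restrict the dimension or the nonlinearity. Planar domains are studied in \cite{RS,RRS1}. Epigraphs are studied in \cite{BCN1,FV,WW,BF}, for $m\le3$ or for $f$ of Allen--Cahn type. See also \cite{RSW}, where the primitive of $f$ is subject to a sign condition, and \cite{FFS} for solutions of finite index when $f=0$ and $m=3$. Our first result settles the conjecture for convex domains, with no such restriction.

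\begin{theorem}\label{th_convex}
Let $\Omega\subsetneq\R^m$ be a convex $f$--extremal domain. Then, up to a rigid motion, $\Omega$ is a half--space or one of the cylinders \eqref{cylinders}. Moreover, $u$ depends only on the distance from $\partial\Omega$.
\end{theorem}

In fact, what matters is that $\Omega$ be confined into a convex region with few flat directions. The domain itself may have any shape and any topology.

\begin{theorem}\label{th_main}
Let $\Omega\subset\R^m$ be $f$--extremal, and let $k$ be the largest dimension of an affine subspace contained in the convex hull of $\Omega$. Assume that $k\le2$ and $k<m$. Then one of the following holds.
\begin{itemize}
\item[(a)] $\Omega$ is a half--space (hence $m\le3$), and $u$ is an increasing function of the distance from $\partial\Omega$.
\item[(b)] Up to a rigid motion,
\[
\Omega=\{(x',x'')\in\R^k\times\R^{m-k}:|x''|<g(x')\}
\]
for some bounded $g\geq0$. The solution depends only on $x'$ and $|x''|$, and it is strictly decreasing in $|x''|$.
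\end{itemize}
\end{theorem}

For $k=0$ this says that Serrin's theorem holds for every domain contained in a convex cone without lines. For $k=1$ it contains the counterpart of the theorem of N. Korevaar, R. Kusner and B. Solomon, \cite{KKS}, on the rotational symmetry of cylindrically bounded surfaces of constant mean curvature. Non--constant profiles $g$ do occur, \cite{Si,FMW}.

In $\R^3$ the assumption only asks that $\Omega$ lie on one side of a plane. We then obtain an analogue of the half--space and convex hull theorems of D. Hoffman and W. Meeks, \cite{HM}.

\begin{theorem}\label{th_R3}
Let $\Omega\subset\R^3$ be $f$--extremal. Then:
\begin{itemize}
\item[(a)] If $\Omega$ lies on one side of a plane $\Pi$, then either $\Omega$ is a half--space, or $\Omega$ and $u$ are symmetric about a plane parallel to $\Pi$.
\item[(b)] The convex hull of $\Omega$ is a ball, a round solid cylinder, a slab, a half--space or $\R^3$.
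\end{itemize}
\end{theorem}

The closest earlier results are due to A. Farina and E. Valdinoci, \cite{FV}, and to N. Beuvin and A. Farina, \cite{BF}, who prove flatness when $\Omega$ is already known to be an epigraph (bounded from below, in \cite{BF}). A half--space theorem for nonlinearities of Allen--Cahn type is in \cite{HLSWW}. We make no claim about non--convex domains with $k\ge3$.

The strategy comes from the half--space theorem for self--shrinkers of S. Pigola and M. Rimoldi, \cite[Theorem 3]{PR}. In their setting, confinement makes a coordinate function a nonnegative supersolution of the drifted Laplacian. Volume growth gives parabolicity, so this function is constant, and no point of first contact is needed. For problem \eqref{problem} a coordinate $z$ satisfies no useful equation. We replace it with the height $\zeta$ of the \emph{midpoints of the vertical chords} of the sets $\{u>s\}$. This function is bounded from below by confinement. Although it is discontinuous, it obeys the energy inequality of a supersolution. The parabolicity of $\R^k$ then forces $\zeta$ to be constant, which means symmetry, unless $\zeta\equiv+\infty$, which means monotonicity.

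Several other ideas are borrowed. Moving chords according to their midpoints is the principle of continuous Steiner symmetrization, developed by F. Brock, \cite{Br}, and applied to bounded overdetermined problems in \cite{BH}. The sign of the interaction between two chords is exploited, for nonlocal equations, in \cite{CHVY,GPSY}. In the monotone case we use the Liouville argument of \cite{BCN2,AC} and a Hamiltonian identity of the kind studied in \cite{Gu}.

\section{Some notations}

From now on $u$ is a bounded solution of \eqref{problem}, extended by zero to $\R^m$. We write $x=(y,z)\in\R^{m-1}\times\R$, we denote partial derivatives by subscripts, and we set
\[
M=\sup u,\qquad \Lambda=\max_{[0,M]}|f|,\qquad L=\sup_\Omega|\nabla u|.
\]
The next estimate is standard.

\begin{lemma}
$L<+\infty$. In particular, $u$ is $L$--Lipschitz on $\R^m$.
\end{lemma}

\begin{proof}
Let $x\in\Omega$ have distance $d\le2$ from $\partial\Omega$, realized at $p$. Let $h\geq0$ be the harmonic function in $\B_d(x)$ with boundary values $u$. Then
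\[
|u-h|\le\frac{\Lambda}{2m}\left(d^2-|\cdot-x|^2\right).
\]
Harnack's inequality gives $h(p+t\nu)\ge2^{1-m}h(x)\,t/d$. Letting $t\to0^+$ we find $2^{1-m}h(x)/d\le c+\Lambda d/m$, whence $u(x)\le Cd$. The claim follows from the interior gradient estimate on balls of radius $\frac12\min\{1,\operatorname{dist}(x,\partial\Omega)\}$.
\end{proof}

We shall use the following facts freely; see \cite{GT} for the elliptic estimates and \cite[Theorem 17.2.6]{Ho} for (iii).
\begin{itemize}
\item[(i)] Every sequence of translates of $u$ subconverges locally uniformly to a function $v$. On $\{v>0\}$ the convergence is $C^2_{\rm loc}$ and $\Delta v+f(v)=0$.
\item[(ii)] The first derivatives of $u$ belong to $W^{2,p}_{\rm loc}(\Omega)$ for all $p<\infty$. They solve one and the same equation $\Delta w+qw=0$, with $q\in L^\infty(\Omega)$.
\item[(iii)] (Unique continuation.) If $w\in W^{2,2}_{\rm loc}$ satisfies $|\Delta w|\le C|w|$ on a connected open set and vanishes on a ball, then $w\equiv0$.
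\end{itemize}

Suppose that $\Omega\subset\{z>0\}$. A \emph{chord} over $y$ at level $s\ge0$ is a connected component $I=(a,b)$ of $\{z:u(y,z)>s\}$, where $0\le a<b\le+\infty$. Its midpoint is
\[
\zeta=\frac{a+b}{2}\in(0,+\infty].
\]
The data of a second chord $\tilde I$ are denoted by $\tilde y,\tilde s,\tilde a,\tilde b,\tilde\zeta$. A chord is \emph{regular} if $s>0$ and $u_z\neq0$ at its finite endpoints. By the implicit function theorem, a bounded regular chord belongs to a family of such chords whose endpoints $a(y,s)$ and $b(y,s)$ are $C^1$ functions of $(y,s)$.

We integrate over chords with respect to the measure $\mu$ given by
\[
\int\psi\,d\mu=\int_{\R^{m-1}}\int_0^{+\infty}\sum_I\psi(I)\,ds\,dy,
\]
the sum running over the chords over $y$ at level $s$. A point $x\in\Omega$ with $u_z(x)\ne0$ is an endpoint of exactly one chord $I_x$ at level $u(x)$. It is the lower endpoint if $u_z(x)>0$, and the upper one otherwise. The length of $I_x$ is lower semicontinuous in $x$, so all the functions below are Borel. By Sard's theorem and the area formula on each vertical line,
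\begin{equation}\label{area}
\int_\Omega\psi(I_x)\,G\,u_z\,dx=\int\psi(I)\,\big[G(y,a)-G(y,b)\big]\,d\mu(I).
\end{equation}
Here $G$ is locally bounded, while $\psi$ is bounded and vanishes on the chords that are not contained in some fixed compact set. In particular, both sides vanish when $G$ is a function of $u$. The area formula also gives, for every $y$ and every interval $J$,
\begin{equation}\label{count}
\int_0^{+\infty}\#\{\text{chords over $y$ at level $s$ with }a\in J\}\,ds\le L\,|J|.
\end{equation}

\section{A Liouville property of the midpoints}

In this section we assume the following confinement condition, for some $k\le\min\{2,m-1\}$.
\begin{itemize}
\item[(C)] $\Omega\subset\{z>0\}$ and, for every $T>0$, the set $\Omega\cap\{z<T\}$ stays at bounded distance from the horizontal subspace $\R^k\times\{0\}$.
\end{itemize}
Since $k\le2$, the space $\R^k$ is parabolic. This means that there are functions $\varphi\in C^\infty_c(\R^k)$, equal to $1$ on a prescribed compact set, with $\int_{\R^k}|\nabla\varphi|^2$ arbitrarily small. If $k=0$ we take $\varphi=1$.

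\begin{theorem}\label{th_dichotomy}
Assume {\rm(C)}. Then one of the following holds.
\begin{itemize}
\item[(a)] $u_z>0$ in $\Omega$.
\item[(b)] For some $t>0$ we have $u(y,z)=u(y,2t-z)$ on $\R^m$, and $u_z<0$ in $\Omega\cap\{z>t\}$.
\end{itemize}
\end{theorem}

Fix $T>0$ and $\varphi\in C_c^\infty(\R^k)$, regarded as a function of $y$. Our test function is
\[
\psi(I)=\varphi(y)^2\,(T-\zeta)_+.
\]
If $\psi(I)\neq0$, then $a<T$ and $b<2T$. Hence, by (C), $I$ lies in a fixed compact set. Since $\psi$ jumps where two chords merge, we avoid differentiating it and regularize the Laplacian instead. Let $u^\e(x)$ be the mean value of $u$ on the cube $x+(-\e,\e)^m$, and set
\[
E_\e=\int_\Omega\psi(I_x)\,(u^\e-u)\,u_z\,dx.
\]

\subsection{The first variation}
The equation and the Neumann condition enter through the next lemma.

\begin{lemma}\label{lem_variation}
$E_\e=o(\e^2)$ as $\e\to0$.
\end{lemma}

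\begin{proof}
At distance greater than $\sqrt m\,\e$ from $\partial\Omega$, the quotient $\e^{-2}(u^\e-u)$ is bounded on bounded sets and tends to $\Delta u/6=-f(u)/6$. The contribution of this region to $\e^{-2}E_\e$ therefore tends to $-\frac16\int_\Omega\psi(I_x)f(u)u_z$, which vanishes by \eqref{area}.

In the remaining layer write $x=p+\e\tau\nu(p)$, with $p\in\partial\Omega$ and $0<\tau\le\sqrt m$, so that $dx=\e(1+o(1))\,d\tau\,dp$. Locally uniformly in $p$ and $\xi$ we have
\[
u(p+\e\xi)=\e c\,\langle\xi,\nu\rangle_++o(\e).
\]
Let $\mathbb E$ denote the mean over $\xi\in(-1,1)^m$, let $r_-=\max\{-r,0\}$, and let $\nu^z$ be the vertical component of $\nu$. Then
\[
\e^{-1}(u^\e-u)(x)\to c\,\mathbb E\,(\tau+\langle\xi,\nu\rangle)_-,\qquad u_z(x)\to c\,\nu^z(p).
\]
If $c=0$ the proof is complete, so let $c>0$.

Call $y$ \emph{good} if the vertical line over $y$ is transversal to $\partial\Omega$. By Sard's theorem almost every $y$ is good. Consequently, almost every $p$ with $\nu^z(p)\ne0$ lies over a good $y$. Such a $p$ is an endpoint of a unique chord $I_p$ at level $0$. By transversality at the other endpoint, if there is one, $\psi(I_x)\to\psi(I_p)$ as $x\to p$.

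Now
\[
\int_0^{\sqrt m}\mathbb E\,(\tau+\langle\xi,\nu\rangle)_-\,d\tau=\tfrac14\,\mathbb E\,\langle\xi,\nu\rangle^2=\tfrac1{12}.
\]
By dominated convergence, the contribution of the layer tends to
\[
\frac{c^2}{12}\int_{\partial\Omega}\psi(I_p)\,\nu^z\,dp
=\frac{c^2}{12}\int_{\R^{m-1}}\ \sum_{p\in\partial\Omega\text{ over }y}\psi(I_p)\operatorname{sgn}\nu^z(p)\,dy .
\]
This is zero, because the two endpoints of each bounded chord cancel.
\end{proof}

\subsection{The interaction of two chords}
Let $\rho$ be the uniform probability density on $(-\e,\e)$, and $\kappa$ the one on $(-\e,\e)^{m-1}$. For a bounded chord $I$ and an arbitrary chord $\tilde I$, define
\[
\mathcal F(I,\tilde I)=(\rho*1_{\tilde I})(a)-(\rho*1_{\tilde I})(b).
\]
The layer cake formula reads
\[
u^\e(y,z)=\int\kappa(y-\tilde y)\,(\rho*1_{\tilde I})(z)\,d\mu(\tilde I).
\]
Thus \eqref{area} yields the absolutely convergent integral
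\begin{equation}\label{pairs}
E_\e=\iint\psi(I)\,\mathcal F(I,\tilde I)\,d\omega,\qquad d\omega=\kappa(y-\tilde y)\,d\mu(I)\,d\mu(\tilde I).
\end{equation}
Note that $\omega$ is symmetric in $I$ and $\tilde I$.

\begin{lemma}\label{lem_interaction}
If $\tilde I$ is unbounded, then $\mathcal F(I,\tilde I)\le0$. If $\tilde I$ is bounded, set $d=\zeta-\tilde\zeta$. Then:
\begin{itemize}
\item[(a)] $\mathcal F(\tilde I,I)=-\mathcal F(I,\tilde I)$ and $d\,\mathcal F(I,\tilde I)\ge0$. Moreover, $\mathcal F=0$ when $d=0$.
\item[(b)] Fix $I$ and $\tilde y\in y+(-\e,\e)^{m-1}$. Summing over the bounded chords $\tilde I$ over $\tilde y$ at level $\tilde s$ with $d\neq0$, we have
\[
\int_0^{+\infty}\sum_{\tilde I}\frac{\mathcal F(I,\tilde I)}{d}\,d\tilde s\le(6+4\sqrt m)L.
\]
\end{itemize}
\end{lemma}

\begin{proof}
If $\tilde I$ is unbounded, then $\rho*1_{\tilde I}$ is nondecreasing, which gives the first claim. Otherwise, let
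\[
\alpha=\frac{|\tilde I|-|I|}{2},\qquad \beta=\frac{|\tilde I|+|I|}{2},\qquad \theta_d(t)=\int_{t-d}^{t+d}\rho.
\]
Since $a-\tilde a=d+\alpha$, $b-\tilde b=d-\alpha$, $a-\tilde b=d-\beta$ and $b-\tilde a=d+\beta$, we find
\[
\mathcal F(I,\tilde I)=\theta_d(\alpha)-\theta_d(\beta).
\]
The function $\theta_d(t)$ is odd in $d$ and even in $t$. For $d>0$ it is nonnegative and nonincreasing in $|t|$. As $|\alpha|\le\beta$, this proves (a).

It also shows that $|\mathcal F|\le|d|/\e$, and that $\mathcal F=0$ unless $|\alpha|<|d|+\e$. Distinguishing the cases $|d|\le\e$ and $|d|>\e$, we deduce
\[
\frac{\mathcal F}{d}\le\frac1\e\,1_{\{|a-\tilde a|<3\e\}}+\frac{|\mathcal F|}{\e}.
\]
By \eqref{count}, the first term contributes at most $6L$.

As for the second, chords over $\tilde y$ at the same level are disjoint, so $\sum_{\tilde I}|\mathcal F|\le2$. Furthermore, if $\mathcal F\neq0$, then an endpoint of $\{y\}\times I$ is within distance $\sqrt m\,\e$ of $\{\tilde y\}\times\tilde I$. Hence $s\geq\tilde s-\sqrt m\,L\e$. By antisymmetry, $|s-\tilde s|\le\sqrt m\,L\e$. The second term therefore contributes at most $4\sqrt m\,L$.
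\end{proof}

We can now derive the energy inequality for $\zeta$. Let $\mathcal A$ be the set of pairs $(I,\tilde I)$ with $\tilde\zeta<\zeta<T$.

\begin{proposition}\label{prop_energy}
There is a constant $C$, independent of $\varphi$, such that
\[
\limsup_{\e\to0}\ \frac1{\e^2}\iint_{\mathcal A}\varphi(\tilde y)^2\,(\zeta-\tilde\zeta)\,\mathcal F(I,\tilde I)\,d\omega\le C\int_{\R^k}|\nabla\varphi|^2 .
\]
The integrand on the left is nonnegative.
\end{proposition}

\begin{proof}
By Lemma \ref{lem_interaction}, the pairs with $\tilde\zeta\ge T$ give a nonpositive contribution to \eqref{pairs}. We discard them and use antisymmetry on the others, to get
\[
-E_\e\ge\iint_{\mathcal A}\big[\psi(\tilde I)-\psi(I)\big]\mathcal F(I,\tilde I)\,d\omega .
\]
On $\mathcal A$ we have $\mathcal F\geq0$, and both $d=\zeta-\tilde\zeta$ and $T-\zeta$ lie in $(0,T)$. Write $\tilde\varphi=\varphi(\tilde y)$ and $\delta=\varphi(\tilde y)-\varphi(y)$. By Young's inequality,
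\[
\psi(\tilde I)-\psi(I)=\tilde\varphi^2d+(2\tilde\varphi\delta-\delta^2)(T-\zeta)\ge\frac12\tilde\varphi^2d-3T^2\,\frac{\delta^2}{d}.
\]
By Lemma \ref{lem_interaction}(b) and \eqref{count},
\[
\iint_{\mathcal A}\delta^2\,\frac{\mathcal F}{d}\,d\omega\le C(m)\,L^2T\e^2\int_{S}\ \sup_{y+(-\e,\e)^{m-1}}|\nabla\varphi|^2\,dy,
\]
where $S$ is the projection of $\Omega\cap\{z<T\}$ on $\R^{m-1}$. According to (C), $S$ lies in the product of $\R^k$ with a bounded set. The conclusion now follows from Lemma \ref{lem_variation}.
\end{proof}

\subsection{Symmetry or monotonicity}

\begin{proof}[Proof (of Theorem \ref{th_dichotomy})]
We claim that $\nabla_{(y,s)}\zeta=0$ at every bounded regular chord. Suppose, on the contrary, that this gradient equals $\xi_0\ne0$ at a chord with data $(y_0,s_0)$. Choose $T$ above the midpoint of this chord, and take $\varphi=1$ on a fixed neighborhood of $y_0$.

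Fix a small $\lambda>0$. Let $(y,s)$ range over a small ball around $(y_0,s_0)$, and let $\xi$ range over a much smaller ball around $\lambda\xi_0$. Consider the chords $I$ and $\tilde I$ of the local family that correspond to $(y,s)$ and $(y,s)-\e\xi$. For all small $\e$ they satisfy
\[
|y-\tilde y|<\e,\qquad |a-\tilde a|<\e,\qquad|b-\tilde b|<\e,\qquad \zeta-\tilde\zeta\ge c_0\e,
\]
with $c_0>0$. Their lengths are bounded away from zero, so
\[
\mathcal F(I,\tilde I)=\frac{a+\e-\tilde a}{2\e}-\frac{\tilde b-b+\e}{2\e}=\frac{\zeta-\tilde\zeta}{\e}\geq c_0.
\]
Moreover, $d\omega=2^{1-m}\e\,dy\,ds\,d\xi$ on these pairs. Thus the left--hand side in Proposition \ref{prop_energy} is bounded from below by a positive constant independent of $\varphi$. This contradicts the parabolicity of $\R^k$, and proves the claim.

If $u_z\geq0$ in $\Omega$, then (a) follows from the strong maximum principle, since $u_z\equiv0$ is incompatible with $\Omega\subset\{z>0\}$.

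Suppose then that $u_z<0$ somewhere. By Sard's theorem on a vertical line, some point is the upper endpoint of a bounded regular chord. By the claim, the midpoints of the nearby chords all have the same height $t$. Hence $u$ agrees with $u^*(y,z)=u(y,2t-z)$ on a nonempty open subset of $\Omega$.

Let $\mathcal O$ be the interior of $\{x\in\Omega:u(x)=u^*(x)\}$. If $x\in\Omega\cap\overline{\mathcal O}$, then $u^*(x)=u(x)>0$, so both functions solve the equation near $x$. Unique continuation gives $x\in\mathcal O$. Therefore $\mathcal O=\Omega$. It follows that $\Omega$ is contained in its mirror image, hence equal to it, and $u=u^*$ on $\R^m$.

In particular, all chords are bounded. The argument above shows that the midpoint of each regular chord lies on a horizontal plane of symmetry. There is only one such plane, for otherwise $\Omega$ would be invariant under a vertical translation. So all regular chords are centered at height $t$.

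If $u_z$ were positive at a point above height $t$, Sard's theorem would produce a regular chord with $a>t$. Thus $u_z\le0$ in $\Omega\cap\{z>t\}$. Since $u$ reaches zero along every upward half--line, $u_z$ cannot vanish identically on a component of this set. The strong maximum principle now gives (b).
\end{proof}

\section{Monotone solutions in a half--space}

In this section we assume that
\begin{equation}\label{monotone}
\inf_\Omega z=0\qquad\text{and}\qquad u_z>0\ \text{ in }\Omega.
\end{equation}
Note that, in this case, $\int u_z\,dz\le M$ on every vertical line.

\subsection{The nonlinearity at the supremum}
For $i=1,\dots,m-1$, set $\sigma_i=u_i/u_z$.

\begin{lemma}\label{lem_caccioppoli}
For every compactly supported Lipschitz function $\phi$ on $\R^m$,
\[
\int_\Omega\phi^2u_z^2|\nabla\sigma_i|^2\le4\int_\Omega u_i^2|\nabla\phi|^2.
\]
\end{lemma}

\begin{proof}
By (ii), the field $W=u_z\nabla u_i-u_i\nabla u_z=u_z^2\nabla\sigma_i$ is divergence free. It is also continuous on $\overline\Omega$. Differentiating $\nabla u=c\nu$ along $\partial\Omega$ we find $\partial_\nu\nabla u=u_{\nu\nu}\,\nu$. Therefore $\langle W,\nu\rangle=0$ on $\partial\Omega$.

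Next, $\sigma_i$ is bounded on bounded sets. Indeed, by Hopf's lemma, $\partial_\nu u_z>0$ at each boundary point where $u_z=0$. If $c>0$, at such a point we would have $\nu^z=0$ and so $\partial_\nu u_z=0$; hence $u_z>0$ on $\overline\Omega$. If $c=0$, then locally $u_z\geq C^{-1}\operatorname{dist}(\cdot,\partial\Omega)$ and $|u_i|\le C\operatorname{dist}(\cdot,\partial\Omega)$.

Now integrate $\operatorname{div}(\phi^2\sigma_iW)$ over the part of $\Omega$ where $\operatorname{dist}(\cdot,\partial\Omega)>\delta$, apply Young's inequality, and let $\delta\to0$. The boundary term tends to zero by the previous observations.
\end{proof}

\begin{lemma}\label{lem_sup}
Write $x=(x',x'')\in\R^k\times\R^{j}$, with $k\le2$ and $j=m-k\geq1$. In addition to \eqref{monotone}, assume that $u$ is nondecreasing in all the directions of a nonempty open cone $\mathcal E\subset\R^{j}$. Then $f(M)=0$.
\end{lemma}

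\begin{proof}
The set $\{u>M/2\}$ has distance at least $M/(2L)$ from $\partial\Omega$. On this set, Harnack's inequality and the gradient estimate, applied to $u_z$, give $|\nabla u_z|\le Cu_z$. Hence
\[
u_z\sum_{i<m}\partial_i\sigma_i=\Delta u-u_{zz}-\sum_{i<m}u_i\frac{u_{zi}}{u_z}=-f(u)+O(|\nabla u|).
\]
By (i), $\nabla u\to0$ along every sequence on which $u\to M$. So, if $f(M)\ne0$, there are $\delta,c_1>0$ such that
\[
\sum_{i<m} u_z^2|\nabla\sigma_i|^2\ge c_1\qquad\text{on }\{u>M-\delta\}.
\]
By monotonicity, this set contains $B\times(x_0''+\mathcal E)$, for some ball $B\subset\R^k$ and some $x_0''$.

Take $0\not\equiv\chi\in C_c^\infty(\mathcal E)$, and $\varphi\in C_c^\infty(\R^k)$ with $\varphi=1$ on $B$. Lemma \ref{lem_caccioppoli} with $\phi=\varphi(x')\chi((x''-x_0'')/R)$ gives
\[
R^j\le CR^j\int_{\R^k}|\nabla\varphi|^2+CR^{j-2}\int_{\R^k}\varphi^2,
\]
where $C$ is independent of $\varphi$ and $R$. Letting $R\to+\infty$ we contradict the parabolicity of $\R^k$.
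\end{proof}

\subsection{Horizontal sections and energy growth}

\begin{proposition}\label{prop_monotone}
Assume \eqref{monotone} and $f(M)=0$. Then:
\begin{itemize}
\item[(a)] some section $\Omega\cap\{z=z_0\}$ contains $(m-1)$--dimensional balls of arbitrarily large radius;
\item[(b)] $\int_{\B_R}|\nabla u|^2\le CR^{m-1}$ for every $R>0$.
\end{itemize}
\end{proposition}

\begin{proof}
Set
\[
P(s)=\frac{c^2}{2}-\int_0^sf.
\]

\emph{Step 1: $P(M)=0$.} The field
\[
u_z\nabla u-\Big(\tfrac12|\nabla u|^2+P(u)\Big)e_m
\]
is divergence free in $\Omega$. Its normal component on $\partial\Omega$ is $c^2\nu^z-c^2\nu^z=0$. We test it with $\phi\in C_c^\infty(\R^{m-1})$ on $\Omega\cap\{z<h\}$. For almost every $h$ we obtain
\begin{equation}\label{flux}
\begin{split}
&\Big|\int_{\Omega\cap\{z=h\}}\phi\,\Big(\tfrac12|\nabla_yu|^2-\tfrac12u_z^2+P(u)\Big)\,dy\Big|\\
&\qquad=\Big|\int_{\Omega\cap\{z<h\}}u_z\langle\nabla_yu,\nabla\phi\rangle\Big|\le LM\int_{\R^{m-1}}|\nabla\phi|.
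\end{split}
\end{equation}
Translating $u$ along a maximizing sequence gives a limit $v\le M$ with $v(0)=M$. Since $f(M)=0$, the strong maximum principle shows that $\{v=M\}$ is open, and so $v\equiv M$. Passing to the limit in \eqref{flux} along these translates, we get
\[
\Big|P(M)\int\phi\Big|\le LM\int|\nabla\phi|\qquad\text{for every }\phi.
\]
Dilating $\phi$ we conclude that $P(M)=0$.

\emph{Step 2: the upper envelope.} Let $U(z)=\sup_yu(y,z)$. This function is Lipschitz and nondecreasing. It is positive exactly for $z>0$, and it tends to $M$ at $+\infty$.

Given $z_0>0$, some limit $v$ of horizontal translates of $u$ satisfies
\begin{equation}\label{touch}
v(y,z)\le U(z)\ \text{ on }\R^m,\qquad v(0,z_0)=U(z_0).
\end{equation}
Then $\Delta_yv(0,z_0)\le0$. Hence $v(0,\cdot)$ touches $U$ from below at $z_0$, with second derivative at least $-f(U(z_0))$. Since $z_0$ is arbitrary,
\[
U''+f(U)\ge0\quad\text{on }(0,+\infty)
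\]
in the barrier sense, and therefore in the sense of distributions. In particular, $U$ is semiconvex. We denote by $U'$ its right derivative. As $U'\geq0$, the function
\[
\mathcal H=\tfrac12(U')^2-P(U)
\]
is nondecreasing. Its limit at $+\infty$ is $-P(M)=0$, because $U$ is bounded.

\emph{Step 3: $U'(0)\ge c$.} Suppose that $U'(0)<c_1<c_2<c$. Fix $A>\Lambda+m$, and then $r>0$ so small that
\[
U(z)\le c_1z\ \text{ on }[0,r],\qquad 2Ar\le c_2-c_1,\qquad c_2+2(A+1)r<c.
\]
Put $\gamma=\min\{r^2,(c_2-c_1)r/2\}$. Choose $(y_1,z_1)\in\Omega$ with $z_1<\min\{r,\gamma/c_2\}$, and let
\[
\Phi=c_2z-Az^2+|y-y_1|^2,\qquad Z=\overline\Omega\cap\{|y-y_1|\le r,\ z\le r\}.
\]
On the compact set $Z$ we have
\[
u-\Phi\le-\tfrac12(c_2-c_1)z-|y-y_1|^2,
\]
whereas $(u-\Phi)(y_1,z_1)>-\gamma$. So the maximum of $u-\Phi$ on $Z$ is attained at a point where $|y-y_1|<r$ and $z<r$. This point is not in $\Omega$, since $\Delta(u-\Phi)>0$ there. Nor is it on $\partial\Omega$, where $\partial_\nu(u-\Phi)\geq c-|\nabla\Phi|>0$. This contradiction proves the claim.

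\emph{Step 4: conclusion.} By Step 3, $\mathcal H(0^+)\ge0$. Together with Step 2, this forces $\mathcal H\equiv0$. Since $U$ takes every value in $(0,M)$, it follows that $P\ge0$ on $[0,M]$.

Moreover, $U$ is not constant, so $P(U)>0$ on some open interval $J\subset(0,+\infty)$. On $J$ we have $U'=\sqrt{2P(U)}$, and thus $U''+f(U)=0$ classically. Take $z_0\in J$ and $v$ as in \eqref{touch}. By the strong maximum principle, the set $\{v=U\}$ is open in $\R^{m-1}\times J$. It is also closed and nonempty, so $v(\cdot,z_0)\equiv U(z_0)>0$. Since $v$ is a locally uniform limit of horizontal translates of $u$, this proves (a).

Finally, choose $0\le\phi\le1$ equal to $1$ on $\B^{m-1}_R$, supported in $\B^{m-1}_{2R}$, and with $|\nabla\phi|\le2/R$. Integrate \eqref{flux} over $h\in(0,R)$. Using $P(u)\ge0$ and $\int u_z^2\,dz\le LM$, we obtain (b).
\end{proof}

\section{Extremal domains in a convex region}

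\subsection{Convex hulls with at most two flat directions}

\begin{proof}[Proof (of Theorem \ref{th_main})]
After a rotation, the closed convex hull of $\Omega$ is $\R^k\times K$, where $K\subset\R^j$, $j=m-k\geq1$, is a closed convex set without lines.

Let $\mathcal E$ be the set of vectors $e\in\R^j\setminus\{0\}$ such that $\langle e,w\rangle>0$ for every nonzero $w$ in the recession cone of $K$. Since $K$ contains no line, $\mathcal E$ is a nonempty open cone. For $e\in\mathcal E$ and $T\in\R$, the set $K\cap\{\langle\cdot,e\rangle\le T\}$ is closed, convex and without half--lines, hence compact. Thus, up to an additive constant, the coordinate $z=\langle x'',e\rangle/|e|$ satisfies (C). Theorem \ref{th_dichotomy} therefore applies in each direction of $\mathcal E$.

Suppose first that $K$ is bounded, so that $\mathcal E=\R^j\setminus\{0\}$. Since $\Omega$ contains no half--line in a direction of $\mathcal E$, alternative (a) of Theorem \ref{th_dichotomy} never occurs. So $u$ has a hyperplane of symmetry orthogonal to each $e\in\mathcal E$. The corresponding reflections preserve $K$, hence they fix its barycenter, which we take as the origin of $\R^j$. They generate $O(j)$, and so $u$ depends only on $x'$ and $|x''|$. The monotonicity in Theorem \ref{th_dichotomy}(b) completes the proof of (b).

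Suppose now that $K$ is unbounded. A hyperplane of symmetry orthogonal to some $e\in\mathcal E$ would make $\langle\cdot,e\rangle$ bounded on $K$, and $K$ would be compact. Hence $u$ is strictly increasing in $\Omega$ along every direction of $\mathcal E$. Fix one of them, and normalize the corresponding coordinate $z$ as in \eqref{monotone}. By Lemma \ref{lem_sup}, $f(M)=0$, so Proposition \ref{prop_monotone} applies.

Each horizontal section of $\Omega$ stays at bounded distance from $\R^k$. By Proposition \ref{prop_monotone}(a), this is possible only if $k=m-1$. In particular, $m\le3$. We now use Lemma \ref{lem_caccioppoli} with the function $\phi$ that equals $1$ on $\B_R$, equals $2-\log|x|/\log R$ on $\B_{R^2}\setminus\B_R$, and vanishes elsewhere. By Proposition \ref{prop_monotone}(b),
\[
\int_{\Omega\cap\B_R}u_z^2|\nabla\sigma_i|^2\le\frac{C}{\log R}\to0,\qquad\text{as }R\to+\infty.
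\]
So each $\sigma_i$ is constant, and the Lipschitz function $u$ is invariant under translations along $e_i-\sigma_ie_m$. Since $\Omega\subset\{z>0\}$, we must have $\sigma_i=0$. Thus $u=u(z)$ and $\Omega=\{z>0\}$, which is (a).
\end{proof}

\begin{proof}[Proof (of Theorem \ref{th_R3})]
If the convex hull of $\Omega$ is not $\R^3$, then $k\le2$ and Theorem \ref{th_main} applies. In case (b) of that theorem, the convex hull is $\R^k\times\B^{3-k}_R$. Any plane that leaves it on one side is parallel to $\R^k$, hence to a plane of symmetry. Both assertions follow.
\end{proof}

\begin{remark}
It is essential that the domain be confined, and not only its boundary. Indeed, the exterior domains constructed in \cite{RRS2} have compact boundary and are not rotationally symmetric.
\end{remark}

\subsection{Convex domains}
For a convex domain the flat directions can be removed beforehand. This is why no restriction on $k$ is needed.

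\begin{proof}[Proof (of Theorem \ref{th_convex})]
After a rotation, $\Omega=\R^k\times\Omega'$, where $\Omega'\subset\R^j$, $j\geq1$, is convex and contains no line. For $h\in\R^k\times\{0\}$, the functions $u$ and $u(\cdot+h)$ solve \eqref{problem} in $\Omega$ with the same Cauchy data. Hence their difference $w$ is $C^1$ across $\partial\Omega$ and belongs to $W^{2,\infty}_{\rm loc}(\R^m)$. It satisfies $|\Delta w|\le C|w|$ on $\R^m$ and vanishes outside $\overline\Omega$. By unique continuation, $w\equiv0$. Therefore $u$ is a bounded solution of \eqref{problem} on $\Omega'$.

If $j=1$, then $\Omega'$ is a half--line or an interval. In the latter case $u$ is even about the center, by uniqueness for the Cauchy problem. If $j\ge2$, we apply Theorem \ref{th_main} to $\Omega'$, whose convex hull contains no line. It follows that $\Omega'$ is a ball and that $u$ is radial on it.
\end{proof}

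\end{document}
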